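\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath,times}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\opt}{\textsc{OPT}}
\def\eps{\varepsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\st}{st}

\begin{document}

\title{Prize-Collecting Steiner Tree in Planar Graphs:\\
An Approximation Scheme with Optimal Dependence on $\eps$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic $(1+\eps)$-approximation for the prize-collecting Steiner tree problem in edge-weighted planar graphs that runs in time $2^{O(1/\eps)}n^{O(1)}$. Under Gap-ETH the exponent $O(1/\eps)$ is optimal, even for the ordinary Steiner tree problem. The scheme of Chekuri, Ene and Korula \cite{CEK} reduces the problem to graphs whose treewidth is exponential in $1/\eps$, and later work gives running times $2^{\mathrm{poly}(1/\eps)}n^{O(1)}$ and $n^{O(1/\eps)}$. Our bound also holds for prize-collecting TSP, and hence for subset TSP and TSP. The main technical result is a way to cut a near-optimal solution recursively, at a total cost of $O(\eps)\opt$, so that every cut is described by $O(1/\eps+\log n)$ bits.
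\end{abstract}

\section{Introduction}

An instance of the prize-collecting Steiner tree problem consists of an undirected graph $G$ with non-negative edge lengths, a root vertex, and a non-negative penalty $\pi(v)$ for every vertex. The cost of a tree containing the root is its length plus the penalties of the vertices it misses, and $\opt$ is the minimum cost. In prize-collecting TSP the tree is replaced by a closed walk. Large penalties on a chosen set of vertices give the Steiner tree problem and subset TSP.

Borradaile, Klein and Mathieu \cite{BKM} gave a polynomial-time approximation scheme (PTAS) for Steiner tree in planar graphs. Chekuri, Ene and Korula \cite{CEK}, and independently Bateni, Hajiaghayi and Marx \cite{BHM}, extended it to the prize-collecting problem. The reduction in \cite{CEK} produces graphs of treewidth $2^{\mathrm{poly}(1/\eps)}$. Eisenstat, Klein and Mathieu \cite{EKM} brought the running time down to $O(n\log n)$ for fixed $\eps$. With the sparsifier of Pilipczuk, Pilipczuk, Sankowski and van Leeuwen \cite{PPSL}, the reduction gives time $2^{\mathrm{poly}(1/\eps)}n^{O(1)}$, with a polynomial of high degree in the exponent. Recently Le \cite{Le} obtained a randomized scheme with running time $n^{O(1/\eps)}$, which also applies to minor-free graphs.

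In this paper we determine the dependence on $\eps$.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given $\eps>0$ and an instance of prize-collecting Steiner tree in a planar graph with $n$ vertices, finds a tree of cost at most $(1+\eps)\opt$ in time $2^{O(1/\eps)}n^{O(1)}$.
\end{theorem}

\begin{theorem}\label{thm:tsp}
The same holds for prize-collecting TSP in planar graphs.
\end{theorem}

\begin{remark}
Unless Gap-ETH fails, rectilinear Steiner tree in the plane has no approximation scheme with running time $2^{o(1/\eps)}n^{O(1)}$ \cite[Theorem 1.2]{KNW}. That problem is Steiner tree in the Hanan grid \cite{Hanan}, a planar graph of quadratic size. The exponent in Theorem~\ref{thm:main} is therefore optimal under Gap-ETH.
\end{remark}

In particular, a $(1+1/\log n)$-approximation takes polynomial time. To our knowledge the bound is new even for Steiner tree and for TSP in weighted planar graphs. For TSP, Klein's scheme \cite{Klein08} takes time $2^{O(1/\eps^2)}n$ with weights and $2^{O(1/\eps)}n$ without them. We do not optimize the polynomial in $n$, and our proof does not cover minor-free graphs. The prize-collecting Steiner forest problem, also studied in \cite{CEK}, is APX-hard in planar graphs \cite{BHM}, so no such theorem is expected for it.

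\subsection{Overview of Techniques}

Let $k$ be about $1/\eps+\log n$. The usual approach builds a spanner of length $f(\eps)\opt$ and contracts a cheap part of it, which leaves treewidth $f(\eps)/\eps$. To reach $2^{O(k)}$ we can afford only a constant in place of $f(\eps)$. We proceed as follows.

\begin{enumerate}
\item Build a \emph{mortar graph} of length $O(\opt)$. The boundary of each face has constant stretch, and any tree attached to the mortar graph collects little penalty for its length.
\item Split the mortar graph recursively along closed curves. A small face on a curve is contracted. A face that is $s$ times too large to contract is sparsified with accuracy $1/\mathrm{poly}(s)$. We show that the crossings of the solution in such a face can be described by $O(s^{0.1})$ bits. Each curve then needs $O(k)$ bits, and the errors charged to one face form a geometric series.
\item The remaining subproblems have few portals and collect little penalty, so their solutions are close to unions of a few shortest paths. They can be cut at negligible cost, except inside certain heavy balls. These balls hold a small fraction of the length, and we return to Step 1 inside them.
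\end{enumerate}

\noindent{\bf Other related work:} Mortar graphs, strips and columns come from \cite{Klein06,BKM}, and our constant-stretch version resembles a decomposition of plane domains by Jones \cite{Jones}. The use of the primal-dual algorithm with scaled penalties is from \cite{CEK}. Trading the number of crossings against their accuracy is the idea of sparsity-sensitive patching \cite{KNW} in Euclidean space. Separators bounded by a Euclidean norm go back to Gazit and Miller \cite{GM}; our proof follows Alon, Seymour and Thomas \cite{AST}. Averaging over separators and cutting at a ratio of two distances also appear in \cite{Le}. Lemma~\ref{lem:density} adapts the classical monotonicity formula for minimal networks.

\noindent{\bf Outline:} Section~\ref{sec:prelim} states two reductions, which are proved in Sections~\ref{sec:mortar} and~\ref{sec:cluster}. Section~\ref{sec:dp} combines them to prove Theorem~\ref{thm:main}, and Section~\ref{sec:tours} treats tours. Two lemmas on plane graphs are proved in the appendices.

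\section{Subproblems and Two Reductions}\label{sec:prelim}

Assume that $\eps$ is small. Let $a$ be the cost of a $2$-approximate tree \cite{GW}; we may assume $a>0$. Cap lengths and penalties at $10a$, round lengths up to positive multiples of $\eps a/n$, rescale, and subdivide the edges. This loses a factor $1+O(\eps)$. From now on graphs are connected plane multigraphs with unit lengths, $n$ is the size of the subdivided graph, and $|F|$ is the number of edges of $F$. Loops created by contractions are removed. A \emph{terminal} is a penalty located at a vertex; several may share a vertex.

Fix a large constant $\lambda\ge480$. Constants in $O(\cdot)$ may depend on $\lambda$. Let $k=O(1/\eps+\log n)$ be an integer exceeding $1/\eps$, $\log_2n$ and a large constant. It suffices to achieve additive error $O(\opt/k)$ in time $2^{O(k)}$. Note that $n^{O(1)}=2^{O(k)}$.

\subsection{Pieces and Decompositions}

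A \emph{label} $(U,Z)$ is a set $U$ of terminals and a set $Z$ of vertices, the \emph{portals}. A \emph{piece} for it is a subgraph $F$ that contains $Z$ and has a portal in every component. We write $\pi(F)$ for the penalty of the terminals of $U$ on $F$, and $\val(F)=|F|-\pi(F)$. A \emph{context} is an abstract multigraph $Q$ on $Z$, and $F$ \emph{fits} $Q$ if $F\cup Q$ is connected. When a piece is attached to the rest of a connected solution at its portals, the rest acts as a context, and any piece fitting that context can be substituted. Let $\st(Z)$ be the length of a shortest tree containing $Z$, or $2$ if that is larger.

A \emph{decomposition} is a rooted tree in which every node has a label and at most two children, and every leaf has a piece. The terminal sets of the children are disjoint subsets of that of the parent. Each portal of the parent is a portal of a child. The graph of a node is the disjoint union of the graphs of its children, glued at their common portals. The decomposition fits $Q$ if the graph of the root does. Its value is the sum of the values of the leaves. The union of the leaves in $G$ is then a piece that fits $Q$ and has no larger value.

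To \emph{cut an edge $xy$ at a via-point $z$}, we replace it by shortest paths from $x$ to $z$ and from $z$ to $y$. The first path stays with $x$, the second stays with $y$, and $z$ is a portal on both sides. This adds at most $2d(x,z)$ to the length.

A label is \emph{plain} if it has at most $\sqrt k$ portals and all its terminals are at portals. A \emph{catalogue} for $(U,Z)$ is a list of $2^{O(k)}$ labels with $O(k)$ portals each. Some are marked \emph{active}, and each terminal belongs to at most $2^{O(\sqrt k)}$ active labels. A decomposition \emph{from} the catalogue has root label $(U,Z)$, depth $O(k^2)$, all labels in the list, and only plain or active leaves. We write $F_t$ and $Z_t$ for the piece and portals of a leaf $t$.

\begin{theorem}[Mortar step]\label{thm:mortar}
Let $(U,Z)$ be a label in $G$ with $|Z|\le\sqrt k$, and let $T$ be a tree containing $Z$ with $|T|\ge2$. In time $2^{O(k)}$ one can compute
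\begin{itemize}
\item a connected $M\supseteq T$ with $|M|=O(|T|+\pi(M)-\pi(T))$, and
\item $k^2$ sets $B\subseteq E(M)$ of size $O(|M|/k)$, each with a catalogue for $(U,Z)$ in $G/B$ whose active labels have $O(k^{0.3})$ portals and no terminal on $M$.
\end{itemize}
Let $\Pi$ be the penalty of the terminals off $M$. If a piece $F$ fits $Q$, then some decomposition from one of the catalogues fits the image of $Q$ and has value at most $\val(F)+O\big((|M|+\sqrt{|F|\Pi})/k\big)$. Its active leaves satisfy
\[
\sum_t\pi(F_t)\le 4|F|/\lambda+O(|M|/k),\qquad \sum_t\st(Z_t)=O(|F|+k^2|M|).
\]
\end{theorem}

\begin{theorem}[Cluster step]\label{thm:cluster}
Let $|Z|=O(k^{0.3})$ and $\Theta=\st(Z)+\pi(U)$. In time $2^{O(k)}$ one can compute a catalogue for $(U,Z)$ whose active labels have at most $\sqrt k$ portals, with the following property. Suppose that $F$ fits $Q$ and that every piece fitting $Q$ has length greater than $\val(F)$. Then some decomposition from the catalogue fits $Q$ and has value at most $\val(F)+O(\Theta/k^4)$. Its active leaves satisfy
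\[
\sum_t\big(|F_t|+\st(Z_t)\big)\le C_0\,\pi(F)+O(\Theta/k^4),
\]
where the constant $C_0$ does not depend on $\lambda$.
\end{theorem}

\subsection{Scaled Penalties and Sparsification}

The terminals are \emph{$s$-poor outside} a connected subgraph $T$ if, in every subgraph $K$ whose components all meet $T$, the terminals not on $T$ have total penalty at most $|K|/s$.

\begin{lemma}\label{lem:poor}
In polynomial time one can attach trees to $T$, each at one vertex, so that the terminals are $s$-poor outside the resulting graph $T'$ and $|T'|-|T|\le2s(\pi(T')-\pi(T))$.
\end{lemma}
\begin{proof}
Contract $T$ to a root and multiply the penalties by $s$. Let $\bar\pi(K)$ be the unscaled penalty missed by a rooted tree $K$. The algorithm of Goemans and Williamson \cite{GW} returns a rooted tree $R$ with $|R|+2s\bar\pi(R)\le2(|K|+s\bar\pi(K))$ for all $K$. Taking $K$ trivial shows that $|R|$ is at most $2s$ times the penalty that $R$ adds. If $R$ is trivial, the inequality says that the terminals are $s$-poor outside $T$. Otherwise add $R$ and repeat.
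\end{proof}

A \emph{disc} $D$ is a plane graph whose outer boundary $\partial D$ is a simple cycle. Cutting open the boundary walk of a face $f$ of a connected subgraph turns the part of $G$ in $f$ into a disc $D_f$, of perimeter $\ell_f$.

\begin{theorem}[{\cite[Theorem 1.7]{PPSL}}]\label{thm:ppsl}
Given a disc of perimeter $\ell$ and $\delta>0$, one can find in time polynomial in its size and $1/\delta$ a subgraph $H$ of length $\mathrm{poly}(1/\delta)\ell$ that contains the boundary. For every set of pairs of boundary vertices, $H$ contains a Steiner forest within additive error $\delta\ell$ of the optimum.
\end{theorem}

\begin{lemma}\label{lem:sparsify}
Let $T$ be connected, $s\ge2$ and $\Theta\ge|T|+\pi(U)$. In time polynomial in $n$ and $s$ one can find a connected $H\supseteq T$ with $|H|\le s^{O(1)}\Theta$ such that the following holds. If $F$ has its portals on $T$ and fits $Q$, then some forest $F'\subseteq H$ fits $Q$ and has $|F'|\le|F|+(|F|+\Theta)/s$ and $\pi(F')\ge\pi(F)-|F|/s$.
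\end{lemma}
\begin{proof}
Lemma~\ref{lem:poor} gives $T'$ with $|T'|\le2s\Theta$. If $T'$ is one vertex, take $H=T'$. Otherwise cut $G$ open along a spanning tree of $T'$ and apply Theorem~\ref{thm:ppsl} with $\delta=1/(4s^2)$. Map the result back to $G$ and keep the component of $T'$. It contains a forest of length at most $|F|+\Theta/s$ that makes all connections that $F$ makes between vertices of $T'$. Discard components without portals. Only terminals off $T'$ are lost.
\end{proof}

\section{The Reduction to Few Portals: Cutting a Mortar Graph}\label{sec:mortar}

In this section we prove Theorem~\ref{thm:mortar}. A disc is \emph{$C$-fat} if the distance between any two boundary vertices along the boundary is at most $C$ times their distance in the disc. The graph $M$ is given by the next lemma, proved in Appendix~\ref{app:mortar}.

\begin{lemma}\label{lem:fat}
In polynomial time one can find a connected $M\supseteq T$ with $|M|=O(|T|+\pi(M)-\pi(T))$, such that the terminals are $\lambda$-poor outside $M$ and $D_f$ is $C$-fat for every face $f$ of $M$. Here $C$ is an absolute constant.
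\end{lemma}

\subsection{A Hierarchy on the Mortar Graph}

A \emph{corner} of a plane graph is a position between two consecutive edges on the boundary walk of a face. The \emph{radial graph} has a node for every vertex and face, and an edge for every corner. A \emph{noose} is a simple cycle of the radial graph. It divides the edges into two nonempty connected sets, and it separates the two edges at a corner exactly when it uses that corner. Appendix~\ref{app:noose} proves the following.

\begin{lemma}\label{lem:noose}
Consider a connected plane graph with at least two edges. Give its faces costs $c(f)>0$, and its edges non-negative weights with total $w$ and maximum $\mu$. In polynomial time one can find a noose whose faces cost at most $12(\sum_fc(f)^2)^{1/2}$ in total, with weight at most $3w/4+\mu$ on each side.
\end{lemma}

Fix numbers $\omega_f\ge\ell_f$ with $\sum_f\omega_f=O(|M|)$, and put
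\[
c_\theta(f)=\begin{cases}\omega_f/\theta&\text{if }\omega_f\le\theta,\\ \min(\omega_f/\theta,k^3)^{0.1}&\text{otherwise.}\end{cases}
\]
We divide $E(M)$ recursively by nooses, down to single edges. Let $A$ be a set in this hierarchy. A face of $M$ is \emph{intact} in $A$ if all its edges are in $A$. The other faces of the plane graph $A$ are \emph{holes}. An \emph{interval} of $A$ is a maximal arc of $\partial D_f$ with all edges in $A$, where $f$ is not intact. Define
\[
\theta^*(A)=\inf\Big\{\theta>0:\sum_{f\text{ intact}}c_\theta(f)^2\le k^2\Big\},\qquad \theta(A)=\max\big(\theta^*(A),|A|/k^3\big).
\]
We divide $A$ by Lemma~\ref{lem:noose}, with cost $c_{\theta(A)}(f)$ on intact faces and $k^{0.3}$ on holes. For each corner of $M$ on the noose, say in face $f$, we add to $B$ the $\lfloor\theta(A)\rfloor$ edges of $\partial D_f$ on either side of it.

Suppose this noose passes through an intact face $f$. If $\omega_f\le\theta(A)$, then $f$ is \emph{small}, its whole boundary is in $B$, and we put $s_f=1$. Otherwise $f$ is \emph{large} and $s_f=\min(\omega_f/\theta(A),k^3)$. The first two intervals of a large face have \emph{price} $s_f^{0.1}$, and its later intervals have price $k^{0.3}$. Intervals of small faces have price $0$.

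The edge weights in Lemma~\ref{lem:noose} rotate through three choices from level to level:
\begin{itemize}
\item weight $1$ on every edge;
\item for each intact face $f$, weight $c_{\theta^*(A)}(f)^2$ on one of its edges (no weight if $\theta^*(A)=0$);
\item for each interval, its price on one of its edges.
\end{itemize}

\begin{lemma}\label{lem:hierarchy}
\begin{enumerate}[(a)]
\item Going down the hierarchy, $\theta$ does not increase, and $|A|$ drops by a constant factor every three levels.
\item The intervals of each $A$ have total price $O(k)$. The vertices shared by $A$ and $E(M)\setminus A$ have $O(k)$ images in $G/B$.
\item $|B|+\sum_f\omega_f/s_f=O(|M|/k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from the definitions and the first choice of weights. So the depth is $O(\log n)=O(k)$. A child has at most one more hole than its parent. Hence the squared costs sum to $k^2+O(k^{1.6})$, and every noose costs $O(k)$.

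A noose uses two corners of each face it visits, so the new intervals have total price $O(k)$. Every third level, each child inherits at most $3/4$ of the old price plus $2k^{0.3}$. The total price thus stays $O(k)$. The boundary walk of a hole is a cyclic sequence of intervals, and every shared vertex is an end of one of them. Intervals of price $0$ are contracted in $G/B$, and the others have price at least $1$. The number of images is at most the total price plus the number of holes. This proves (b).

If $\theta^*(A)>0$, the sum defining it equals $k^2$ at $\theta^*(A)$. After a division with the second weights, the sum at this value is at most $0.81k^2$ in each child. Since $c_{0.9\theta}\le c_\theta/0.9$, the value $\theta^*$ drops by a factor $0.9$ every three levels. Also
\[
\theta\,c_\theta(f)^2\le\omega_f\min\big(\omega_f/\theta,(\theta/\omega_f)^{0.8}\big).
\]
The sets in which $f$ is intact form a path from the root. Summing a geometric series for each $f$ gives
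\[
k^2\sum_A\theta^*(A)=\sum_f\ \sum_{\substack{A:\ \theta^*(A)>0\\ f\text{ intact in }A}}\theta^*(A)\,c_{\theta^*(A)}(f)^2=O\Big(\sum_f\omega_f\Big).
\]
As $\sum_A|A|=O(k|M|)$, we get $\sum_A\theta(A)=O(|M|/k^2)$. A face or hole of cost $c$ on the noose of $A$ adds $O(c\,\theta(A))$ edges to $B$. An intact face of cost $c$ on it has $\omega_f/s_f\le c\,\theta(A)+\omega_f/k^3$. Each noose costs $O(k)$, so (c) follows.
\end{proof}

\begin{lemma}\label{lem:average}
One can construct $k^2$ such hierarchies so that, for every face $f$, the average of $1/s_f$ is $O(1/k)$.
\end{lemma}
\begin{proof}
Let $y_f$ be the sum of $1/s_f$ over the hierarchies built so far, and let $p_f=2^{y_f}/\sum_g2^{y_g}$. Build the next one with $\omega_f=\ell_f+p_f|M|$. Then $\sum_fp_f/s_f=O(1/k)$ by Lemma~\ref{lem:hierarchy}(c), so $\sum_g2^{y_g}$ grows by a factor $1+O(1/k)$. After $k^2$ rounds it is $2^{O(k)}$, and $y_f=O(k)$.
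\end{proof}

\subsection{Cutting the Solution Inside a Face}

Fix a large face $f$, and write $D=D_f$ and $\ell=\ell_f$. Distances are measured in $D$, and all terminals are strictly inside $f$. An edge is \emph{within $r$} of a set if both its ends are. Put $\beta=4/(\lambda+1)<1/120$. We first show that a near-optimal piece cannot concentrate near a few boundary points.

\begin{lemma}\label{lem:density}
Let $F$ be a piece in $D$ with at most $q$ portals off $\partial D$. Suppose it fits $Q$ and its value is within $\Delta$ of the minimum among pieces in $D$ that fit $Q$. Let $X$ be a nonempty set of boundary vertices, and let $m(t)$ count the edges of $F$ within $t$ of $X$. For integers $r,\tau\ge1$,
\[
m(r)=O\Big(\tau^\beta\big((|X|+q)r+|F|/\tau\big)+\Delta\Big).
\]
\end{lemma}
\begin{proof}
Fix $t\ge1$. Call a vertex $x$ near if it is within $t$ of $X$, and let $p(x)$ be a closest vertex of $X$. Delete the $m(t)$ edges between near vertices. For each surviving edge with a near end $x$, add a shortest path from $x$ to $p(x)$. Do the same for each near portal off $\partial D$. These paths have total length at most $P=t\,(m(t+1)-m(t)+q)$. Finally, add the boundary arcs of length $C(2t+1)$ on both sides of every vertex of $X$.

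By fatness, the arcs join $p(x)$ to $p(y)$ whenever $x,y$ are adjacent near vertices. They also join each near boundary vertex $x$ to $p(x)$. After discarding components without portals, we thus have a piece that fits $Q$. It loses only terminals on deleted edges. The deleted edges and the added paths form a graph whose components all meet $\partial D$, so the lost penalty is at most $(m(t)+P)/\lambda$. Therefore
\[
m(t)\le P+(m(t)+P)/\lambda+O(t|X|)+\Delta.
\]
With $y(t)=m(t)-2\Delta$ and a suitable $K=O(|X|+q)$, this gives
\[
(1-\beta/2)\,y(t)\le t\,(y(t+1)-y(t))+(\beta/2)Kt.
\]
So $y(t)\ge Kt$ implies $y(t+1)\ge(1+(1-\beta)/t)\,y(t)\ge(1+1/t)^{1-\beta}y(t)$. If $y(r)\le\tau^\beta Kr$ we are done. Otherwise induction shows that $y(t)\ge(t/r)^{1-\beta}y(r)\ge Kt$ for $r\le t\le\tau r$. Since $y(\tau r)\le|F|$, we get $y(r)\le\tau^{\beta-1}|F|$.
\end{proof}

The intervals of $f$ form a tree, whose root $\partial D$ we also call an interval. The root is \emph{split} into two children, and every other split has at most three. An interval that is never split has at most two edges.

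\begin{lemma}\label{lem:face}
Let $U_f$ be a set of terminals inside $f$ with $\pi(U_f)\le s_f^2\ell$. Let $F_f$ be a piece in $D$ with portal set $Y\subseteq V(\partial D)$ that fits a given context. It can be replaced by pieces $P(I)$, one for each interval, with disjoint terminal sets and total value at most $\val(F_f)+O(\ell/s_f)$. Glued at via-points, they fit the same context. Moreover:
\begin{enumerate}[(a)]
\item Each vertex of $Y$ is assigned to one $P(I)$ as a portal, and lies on $I$. If $I$ is split, this vertex has the same image in $G/B$ as an end of a child of $I$.
\item Each $I\ne\partial D$, of price $b$, has a \emph{code}. It is one of $2^{O(b)}$ candidates that can be listed without knowing $F_f$. The code determines the set $U(I)$ of terminals given to $I$ and its descendants. It also lists $O(b)$ via-points, including all those at which their pieces are glued to other pieces.
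\item Each terminal belongs to a candidate for $U(I)$ for only $O(\log n)$ intervals $I$.
\item The values $\st(\cdot)$ of the portal sets of the pieces sum to at most $\sum_I|P(I)|+O(k^2\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Cores.} For $I\ne\partial D$, let $I^\circ$ consist of the vertices of $I$ that are not joined to an end of $I$ by a subpath of $I$ with all edges in $B$. The ends themselves are excluded. The core of a child lies in the core of its parent. Let $O_I$ consist of the boundary vertices that are not inner vertices of $I$. Put
\[
\rho_I(x)=d(x,I^\circ)+d(x,O_I),\qquad \phi_I(x)=d(x,I^\circ)/\rho_I(x),
\]
and put $\phi_I=1$ if the core is empty. Suppose $I$ was created when $A$ was divided. A boundary arc from $I^\circ$ to $O_I$ passes through an end of $I$, and has length at least $\max(1,\theta(A))$ by the choice of $B$. Fatness gives
\begin{equation}\label{eq:rho}
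C\rho_I(x)\ge\max(1,\theta(A)),\qquad (C+1)\rho_I(x)\ge d(x,\text{ends of }I).
\end{equation}
Along an edge at $x$, the function $\phi_I$ changes by at most $1/\rho_I(x)$. If $\phi_I(x)\le1/3$, then $2d(x,I^\circ)\le d(x,O_I)$, and so $d(x,I^\circ)\le|I|$. For edge-disjoint $I,J$ we have $J^\circ\subseteq O_I$ and $I^\circ\subseteq O_J$. Hence the sets $\{\phi_I\le1/3\}$ and $\{\phi_J\le1/3\}$ are disjoint.

\emph{Stages.} The first stage starts at $I_0=\partial D$, performs only its split, and uses $s=\lceil2s_f\rceil$ and $q=1$. The second stage is run for each child $I_0$ of $\partial D$ in turn, on the piece and terminals it has received. It performs all splits from $I_0$ down. It uses $s=2k^3$, and $q$ is one more than the number of via-points of the first stage. We will see that $q=O(s^{6\beta})$ and that these via-points are within $O(\ell)$ of $\partial D$. In both stages the splits have depth $O(s)$, and $\theta(A)\ge|I|/s$ whenever $I$ is split by the noose of $A$.

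A stage first replaces its piece by one of minimum value in the current context. Let $T_0$ be $\partial D$, together with shortest paths to the earlier via-points in the second stage. It fits every context and has length $O(q\ell)$. Since the terminals are $\lambda$-poor, the optimal piece has length $O(q\ell)$. Now apply Lemma~\ref{lem:sparsify} to $T_0$ with parameter $s^5$ and $\Theta=O(s^2\ell)$. We get $H$ with $|H|\le s^{O(1)}\ell$, and a piece $F\subseteq H$ of length $O(s\ell)$ whose value is within $O(\ell/s^3)$ of the minimum.

Let $\Lambda$ be a large constant times $qs^{5\beta}$. For a boundary vertex $v$, call $(v,r)$ \emph{crowded} if $F$ has more than $\Lambda r$ edges within $r$ of $v$. For fixed $r$, take a maximal set $X$ of such vertices at mutual distance more than $2r$. Lemma~\ref{lem:density} with $\tau=s^5$ gives
\[
\Lambda r|X|\le m(3r)\le\Lambda r|X|/2+O(\ell/s^3).
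\]
So only $O(\ell/s^3)$ edges of $F$ are within $r$ of some $v$ with $(v,r)$ crowded.

\emph{One split.} We maintain vertex sets $R(I)$, starting with $R(I_0)=V(D)$. To split $I$, draw $u$ uniformly from $[1/6,1/3]$, and round it down to a multiple $\bar u$ of $1/(6s^4)$. For each child $J$, put
\[
R(J)=R(I)\cap\{\phi_J\le u\},\qquad U(J)=U(I)\cap\{\phi_J\le\bar u\}.
\]
The remaining vertices and terminals go to $P(I)$. An interval that is never split keeps all of them. The terminals that are parted from their location have expected penalty $O(\pi(U(I))/s^4)$.

We cut each edge of $F[R(I)]$ whose ends go to different parts. Only edges within $O(|I|)$ of $I$ can be affected. Assign to such an edge a pair $(v,r)$, where $v$ is one of the at most four ends of the children, $r\ge\max(1,|I|/s)$ is a power of two, the edge is within $r$ of $v$, and $r$ is as small as possible. There are $O(\log s)$ pairs, all with $r=O(|I|)$. By \eqref{eq:rho}, the edge is cut with probability $O(1/r)$.

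Call $(v,r)$ \emph{full} if $H$ has more than $s^cr$ edges within $2r$ of $v$, for a large constant $c$. If the pair is crowded or full, the via-point is $v$. Otherwise it is a closest point in a fixed $(r/s^4)$-net of the vertices of $H$ within $r$ of $v$. Since $H$ is connected and the pair is not full, this net has $s^{O(1)}$ points. Thus the via-points come from a set of size $s^{O(1)}$ determined by $H$ and the split. The expected number of distinct via-points is $O(\Lambda\log s)$.

By Markov's inequality we can fix $u$ so that the number of via-points, the added length and the lost penalty are each at most four times their expectation. In particular, the first stage has $O(s^{6\beta})$ via-points.

\emph{The error of a stage.} The lost penalty is $O(s\cdot\pi(U_f)/s^4)=O(\ell/s)$. Cuts at net points add length $O(\Lambda\sum_I|I|/s^4)=O(\ell/s)$. For a crowded or full pair $(v,r)$, the expected added length is at most a constant times the number of edges of $F$ within $r$ of $v$.

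There are $O(s)$ values of $r$ in the stage. Fix one, and fix an edge. The boundary vertices $v$ for which this edge is within $2r$ of $v$ lie on an arc of length $O(r)$. At each depth, that arc meets $O(1)$ intervals of length $\Omega(r)$. So the edge is counted for $O(s)$ splits. Crowded pairs therefore contribute $O(s^2\cdot\ell/s^3)$. A full pair that is not crowded contributes $O(\Lambda r)$, which we charge to its $s^cr$ edges of $H$. Such pairs contribute $O(s^2\Lambda|H|/s^c)$ in total. For large $c$ the error of the stage is $O(\ell/s)$.

\emph{The four properties.} For $I\ne I_0$, the set $R(I)$ contains $I^\circ$ and avoids $O_I$. This gives (a).

The \emph{record} of a split consists of $\bar u$ and the via-points. The code of $I$ consists of the record of the first split and the records of the last $c'\log k$ splits leading to $I$, for a large constant $c'$. The first record determines the graph $H$ of the second stage. A record takes $O(\Lambda\log^2s)$ bits. So a code takes $O(s^{12\beta})=O(s^{0.1})$ bits, with $s$ the parameter of the stage that created $I$.

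Older splits do not matter. Let $J$ be an ancestor of $I$ created by an older split of the second stage, when $A$ was divided. Lemma~\ref{lem:hierarchy}(a) gives $|I|+1\le3|A|/k^4\le\theta(A)/(10C)$. By \eqref{eq:rho}, we have $\phi_J\le1/10$ on all vertices within $|I|+1$ of $I^\circ$. So that split neither restricts $U(I)$ nor cuts an edge at $R(I)$. This proves (b).

Every candidate for $U(I)$ lies in $\{\phi_I\le1/3\}$. The intervals in (c) are therefore nested, which proves (c). For (d), each $P(I)$ has $O(k)$ components once the images of its boundary portals are identified; we measure $\st$ in $G/B$. Each component comes within $O(|I|)$ of $I$, or within $O(\ell)$ for the three top intervals. Since $\sum_I|I|=O(k\ell)$, joining the components costs $O(k^2\ell)$ in total.
\end{proof}

\subsection{Completing the Reduction}

\begin{proof}[Proof of Theorem~\ref{thm:mortar}]
Take $M$ from Lemma~\ref{lem:fat} and the hierarchies of Lemma~\ref{lem:average}. Consider one of them. Make a plain piece of each edge of $F\cap M$, and of each vertex of $F\cap M$ with its terminals. Each vertex of $M$ is assigned in advance to an incident edge of $M$. Let $F_f$ be the part of $F$ inside $f$, drawn in $D_f$, with its boundary vertices as portals. We glue all these pieces in $G/B$.

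If $f$ is small, delete $F_f$. The boundary of $f$ is one vertex of $G/B$, and $\val(F_f)\ge0$ because the terminals are $\lambda$-poor. So nothing is lost.

Treat the large faces one after another. First replace $F_f$ by a piece of minimum value in its context. That value is at most $\min(|F_f|,\ell_f)$. The new piece therefore has length at most $2\min(|F_f|,\ell_f)$ and collects at most $\sqrt{|F_f|\ell_f}$. Let $\pi_f$ be the total penalty inside $f$. If $\pi_f\le s_f^2\ell_f$, let $U_f$ contain all terminals inside $f$. Otherwise let $U_f$ be empty, which loses at most $\sqrt{|F_f|\pi_f}/s_f$. Then apply Lemma~\ref{lem:face}.

By Lemma~\ref{lem:average} and Cauchy--Schwarz, some hierarchy has $\sum_f\sqrt{|F_f|\pi_f}/s_f=O(\sqrt{|F|\Pi}/k)$. The errors of Lemma~\ref{lem:face} total $O(|M|/k)$ by Lemma~\ref{lem:hierarchy}(c). This gives the bound on the value.

The pieces $P(I)$ will be the active leaves. In one face their total value is at most $2|F_f|+O(\ell_f/s_f)$. Every component of their union meets $\partial D_f$, so together they collect at most $1/\lambda$ times their total length. That length is thus at most $4|F_f|+O(\ell_f/s_f)$. Summing over $f$ and using Lemma~\ref{lem:face}(d) gives both bounds on the active leaves.

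We arrange the pieces along the hierarchy. Below a set $A$ we place the plain pieces assigned to its edges, all pieces of its intact faces, and the pieces of its intervals and their descendants. The resulting terminal set is determined by $A$ and the codes of its intervals. As possible portals of $A$ we take the images of $Z$, the images of the vertices shared with $E(M)\setminus A$, and the via-points in these codes. There are $O(k)$ of them by Lemma~\ref{lem:hierarchy}(b). We keep those needed for gluing, and those in $Z$ that occur below $A$.

These portals suffice. For via-points this is Lemma~\ref{lem:face}(b). By Lemma~\ref{lem:face}(a), pieces below $A$ attach to the mortar graph only at images of vertices of $A$. All other pieces attach only at images of vertices incident with $E(M)\setminus A$. A connected component of $B$ that meets both kinds contains a shared vertex.

The node for $A$ is formed by adding, one at a time, its two children and the $O(k)$ pieces $P(I)$ of the intervals split by its noose. A single edge $A$ is formed from $O(1)$ pieces. So the depth is $O(k^2)$.

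To build the catalogue, list for each $A$ the $2^{O(k)}$ choices of codes for the intervals of $A$ and of its children. Each choice determines the $O(k)$ terminal sets just used and $O(k)$ possible portals. List all unions of the former with all subsets of the latter. The label of $P(I)$ has $O(k^{0.3})$ portals, chosen from at most four boundary images and the codes of $I$ and its children. It has $2^{O(k^{0.3})}$ candidates, which we mark active. By Lemma~\ref{lem:face}(c), each terminal is in $2^{O(\sqrt k)}$ active labels.
\end{proof}

\section{Subproblems with Few Portals: Isolating Heavy Balls}\label{sec:cluster}

We use the following consequence of the Klein--Plotkin--Rao decomposition \cite{KPR,KLMN}. There is a constant $\kappa$ such that, for a planar graph and $R>0$, one can find in polynomial time $\kappa$ partitions into sets of diameter at most $R/4$, with every ball of radius $a=R/(4\kappa)$ contained in a set of some partition. Shrink each set to the vertices whose $a$-ball it contains. This gives families $\mathcal X_1,\dots,\mathcal X_\kappa$ that together cover the graph, such that distinct sets in one family are more than $a$ apart. We fix these families for every power of two $R$.

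\begin{proof}[Proof of Theorem~\ref{thm:cluster}]
Let $m=|Z|$. A Steiner tree on $Z$ fits $Q$, so the hypothesis gives $|F|\le\Theta$. Apply Lemma~\ref{lem:sparsify} with $s=k^4$ to an optimal Steiner tree on $Z$, computed by \cite{DW}. This gives $H$ and a forest $F'\subseteq H$ of value at most $\val(F)+3\Theta/k^4$.

\emph{Heavy balls.} The paths of $F'$ between portals split into at most $2m$ edge-disjoint paths whose ends are portals or branch vertices. Replace each by a shortest path and discard the rest of $F'$. The result fits $Q$, so its length exceeds $\val(F)$. The total saving is thus at most $\Delta=\pi(F)+2\Theta/k^4$.

It follows that balls of radii $r_i$ together contain at most $\Delta+4m\sum_ir_i$ edges of $F'$. To see this, scan each of the paths. On reaching an edge inside the $i$th ball, jump to the last vertex of the path in that ball, at cost at most $2r_i$. This removes all edges inside the balls and uses each ball at most once per path.

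Put $\Lambda=40m$. A ball of integer radius $r\ge1$ is \emph{heavy} if it contains at least $\Lambda r$ edges of $F'$. Let $h(x)$ be the maximum of $0$ and of $3r-d(x,y)$ over heavy balls with center $y$ and radius $r$. The function $h$ is $1$-Lipschitz. Choose disjoint heavy balls greedily by decreasing radius, and let $N$ count the edges of $F'$ inside their fivefold enlargements. Then $\sum_ir_i\le N/\Lambda$, so $N\le\Delta+N/2$ and $N\le2\Delta$. Every edge with an end where $h>0$ is counted by $N$, and $h\le3N/\Lambda$ everywhere.

\emph{Clusters.} We split $V(F')$ recursively. A cluster $K$ at scale $R$ has diameter at most $R$ and a terminal set $U(K)$. The first cluster is $V(F')$, with terminal set $U$ and scale the least power of two that is at least $n$.

To split $K$, take the families for $R$, and let $g_i$ be the distance to $\bigcup\mathcal X_i$. Draw $u$ uniformly from $[0,a/4]$, and round it down to a multiple $\bar u$ of $a/k^5$. The \emph{address} of $x$ under $u$ is $(i,X)$, where $i$ is least with $g_i(x)\le u$, and $X$ is the unique set of $\mathcal X_i$ within $a/4$ of $x$. A child consists of the vertices of $K$ with one address under $u$. It receives the terminals of $U(K)$ with that address under $\bar u$. Both lie within $a/4$ of $X$, in a set of diameter at most $R/2$. The child has scale $R/2$, and its \emph{center} is a fixed vertex of $X$. The first cluster has an arbitrary center.

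We write off every terminal of $U(K)$ with $|g_i-u|\le3a/k^5$ for some $i$. Each terminal is written off with probability $O(1/k^5)$, and each edge of $F'[K]$ is separated with probability $O(1/R)$. By Markov's inequality we can fix $u$ so that
\begin{enumerate}[(i)]
\item the penalty written off is $O(\pi(U(K))/k^5)$;
\item $O(|F'[K]|/R)$ edges are separated;
\item the sum of $h(x)+h(y)$ over separated edges $xy$ is $O(1/R)$ times its sum over $F'[K]$.
\end{enumerate}

Put $L=\lceil\log_2(100\kappa k^5)\rceil$. A cluster $K$ is a leaf if one of the following applies, tested in this order.
\begin{itemize}
\item Some vertex of $K$ has $h\ge2R$. The leaf is active, and $h\ge R$ throughout $K$.
\item Some vertex of $K$ has $|g_i-u|\le2a/k^5$, with $g_i,u,a$ taken from the split $L$ levels above. All terminals of $U(K)$ located in $K$ were written off at that split. We give the leaf no terminals, so it is plain.
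\item $R<1$. Then $K$ is one vertex, which we make a portal. The leaf is plain.
\end{itemize}
If $K$ is split, then $h<2R$ on $K$. So no ball of radius at least $R$ centered in $K$ is heavy, and $O(\Lambda)$ edges are separated.

\emph{Via-points and error.} Call a cluster full if $H$ has more than $k^cR$ edges within $2R$ of its center, for a large constant $c$. In a full cluster, cut the separated edges at the center. Otherwise cut them at closest points of a fixed $(R/k^5)$-net of the vertices of $H$ within $R$ of the center. This net has $k^{O(1)}$ points. The piece of a leaf $K$ is $F'[K]$ with its halves of the cut edges.

There are $O(k)$ levels. By (i) and (ii), the terminals written off and the cuts at net points cost $O(\Theta/k^4)$ in total. Splitting a full cluster costs $O(|F'[K]|)$. At one scale, choose a maximal set of vertices in split full clusters at mutual distance more than $6R$. Each has more than $k^cR$ edges of $H$ within $3R$, and fewer than $7\Lambda R$ edges of $F'$ within $7R$. These clusters therefore contain at most $7\Lambda|H|/k^c$ edges of $F'$. For large $c$, their cost over all scales is $O(\Theta/k^4)$.

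\emph{The active leaves.} Their total length is at most $N+O(\Theta/k^4)$. In an active leaf $K$, every component contains a vertex of $Z\cap K$ or an end in $K$ of a cut edge. We can join this vertex $x$ to a fixed vertex of $K$ at cost at most $R\le h(x)$. The vertices of $Z$ account for at most $3mN/\Lambda=O(N)$. By (iii), the cut edges account for at most a constant times
\[
\sum_{xy\in F'}\ \sum_{R>\max(h(x),h(y))/2}\frac{h(x)+h(y)}R=O(N).
\]
Since $R\ge1/2$, this also pays for the convention $\st\ge2$. As $N\le2\Delta$, we obtain the required bound, and its leading constant depends only on $\kappa$.

\emph{The catalogue.} Suppose a cluster of scale $R$ is split, so that the second test did not stop it. At the split $L$ levels above, all vertices within $3R$ of this cluster have the same address, under both $u$ and $\bar u$. That split therefore cuts no edge at a descendant of the cluster, and does not restrict the descendant's terminal set.

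Hence the label of a cluster depends only on the addresses, rounded thresholds and via-points of the last $L+2$ splits. Its portals are among $Z$, these via-points, and its only vertex if $R<1$. There are $O(\Lambda\log k)\le\sqrt k$ of them. Given the scale and the indices $i$, any one vertex of $K$ or terminal of $U(K)$ determines the sets $X$ in these addresses. The rest takes $O(\Lambda\log^2k)=O(\sqrt k)$ bits.

List all labels with such a description and mark them active. Each terminal is in $2^{O(\sqrt k)}$ of them. Also list their versions without terminals. A cluster has $O(k)$ children, since each contains a vertex of $Z$ or an end of a cut edge. We merge them in a fixed order of addresses. An intermediate label is described by the data of the cluster, the data of its split, a position in this order and a subset of the portals. Listing these as well completes the catalogue.
\end{proof}

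\section{A Dynamic Program for Prize-Collecting Steiner Tree}\label{sec:dp}

A \emph{table} for a label is a set of $2^{O(k)}$ pieces. If $|Z|\le\sqrt k$, the \emph{Steiner table} contains, for each partition of $Z$, a union of optimal Steiner trees for its classes. It can be computed in time $2^{O(k)}$ \cite{DW}. If $F$ fits $Q$, then some entry of length at most $|F|$ fits $Q$. For a plain label this entry has value at most $\val(F)$.

\begin{lemma}\label{lem:dp}
Given a catalogue for $(U,Z)$ and tables for its plain and active labels, one can compute in time $2^{O(k)}$ a table for $(U,Z)$ with the following property. If a decomposition from the catalogue fits $Q$ and takes its leaves from the given tables, then some entry of no larger value fits $Q$.
\end{lemma}
\begin{proof}
We use the theorem of Bodlaender, Cygan, Kratsch and Nederlof \cite{BCKN}. Given a family $\mathcal A$ of weighted partitions of a $p$-element set, it finds in time $|\mathcal A|2^{O(p)}$ a subfamily of size at most $2^p$. For every partition $\mathcal Q$, the subfamily contains a lightest member of $\mathcal A$ whose join with $\mathcal Q$ has one class, if there is such a member.

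For each label, store decompositions in whose graph every component contains a portal, with their values and their partitions of the portals. Begin with the given tables. In one round, form all decompositions whose root has stored children, and then reduce the family of each label by the theorem. Perform $O(k^2)$ rounds. In a decomposition that fits $Q$, everything outside a subtree acts as a context for it. By induction on height, each subtree can be exchanged for a stored one of no larger value, and the whole still fits $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algorithm alternates two kinds of calls, in generations $g=0,\dots,\lceil\log_2k\rceil$. Plain labels receive their Steiner tables, and graphs with fewer than two edges are solved directly.

A \emph{mortar call} applies Theorem~\ref{thm:mortar}, and makes a cluster call of the same generation for each active label. It then applies Lemma~\ref{lem:dp} in each $G/B$. It lifts the entries to $G$ by adding the components of $B$ that they touch, and returns all of them.

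A \emph{cluster call} of the last generation returns its Steiner table. Any other cluster call applies Theorem~\ref{thm:cluster}, and makes a mortar call of the next generation for each active label $(U',Z')$, with a tree of length $\st(Z')$. It returns the table from Lemma~\ref{lem:dp} together with its Steiner table.

We start with a mortar call that has all terminals, the root as its only portal, and a $2$-approximate tree $T$, extended to two edges if necessary. The output is a spanning tree of the best entry. Each call takes time $2^{O(k)}$ and has at least one terminal. Each terminal takes part in $2^{O(\sqrt k\log k)}$ calls. The total time is $2^{O(k)}$.

To bound the error, start with an optimal tree and take the decomposition given by Theorem~\ref{thm:mortar}. Treat its leaves one after another, each in the context formed by the current other leaves. Exchange each for a table entry, applying the same procedure recursively at active leaves. If the hypothesis of Theorem~\ref{thm:cluster} fails at a leaf, its Steiner table gives an exchange without loss. By Lemma~\ref{lem:dp}, the error of the algorithm is at most the sum of all losses in this process.

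Let $\Pi\le2\opt$ be the penalty off the initial tree. Over the mortar calls of generation $g$ visited by the process, let $W_g$, $M_g$ and $\Pi_g$ be the sums of $|F|+|T|$, of $|M|$, and of $\pi(M)-\pi(T)$. These calls have disjoint terminal sets, and terminals on $M$ are not passed on. Hence
\[
W_0=O(\opt),\qquad \sum_g\Pi_g\le\Pi,\qquad M_g=O(W_g+\Pi_g).
\]
The pieces in the cluster calls of generation $g$ collect at most $4W_g/\lambda+O(M_g/k)$. Their values of $\Theta$ sum to $O(W_g+k^2M_g+\Pi)$. Choose $\lambda\ge16C_0$. For large $k$, Theorem~\ref{thm:cluster} gives
\[
W_{g+1}\le W_g/2+O(\Pi/k),\qquad\text{so}\qquad W_g=O\big((2^{-g}+1/k)\opt\big).
\]
The losses in the two reductions, including the sets $B$, sum to
\[
\sum_gO\Big(\frac{W_g+\Pi_g+\sqrt{W_g\Pi}}k+\frac{\Pi}{k^4}\Big)=O(\opt/k).
\]
The cluster calls of the last generation lose at most what their pieces collect. This is $O(W_g+M_g/k)=O(\opt/k)$. Cost and value differ by the total penalty, which is fixed, so the output has cost $(1+O(1/k))\opt$.
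\end{proof}

\section{Prize-Collecting TSP}\label{sec:tours}

\begin{proof}[Proof of Theorem~\ref{thm:tsp}]
The optimal tree and tour costs are within a factor two, so the rounding and the initial tree are unchanged. Pieces are now multisets of edges, counted with multiplicity. A piece fits $Q$ if $F\cup Q$ is connected and all its degrees are even. A context matters only through its components and degree parities, so we may assume that it has $O(|Z|)$ edges. Lemma~\ref{lem:dp} holds if we keep a separate family for each parity pattern on the portals and discard decompositions with any other odd vertex. Cutting an edge at a via-point preserves parities. Three further changes are needed.

\emph{Restoring connections.} By using each edge of a connected graph once or twice, one can realize any even set of its vertices as the odd vertices. We do this for $\partial D$, for $T_0$, for the Steiner tree in Section~\ref{sec:cluster}, and for the components of $B$ when lifting entries, once per parity pattern. Only constants change.

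In Lemma~\ref{lem:density}, keep one path for each surviving edge with a near end. Use one or two paths for each near portal off the boundary, according to parity. The deleted edges and the added paths then have even total degree at each vertex off the boundary. Each component of their union has all its boundary vertices in one component of the arcs. So doubling some arc edges restores all parities. The coefficient of $m(t+1)-m(t)$ is unchanged, and the lemma holds.

\emph{Sparsification.} In Lemma~\ref{lem:sparsify}, use Klein's subset spanner \cite{Klein06} in place of Theorem~\ref{thm:ppsl}. It has length $O(s^4|T'|)$ and preserves distances between vertices of $T'$ within a factor $1+1/s$. Break an Euler tour of $F\cup Q$ at the vertices of $T'$, and replace each resulting walk in $F$ by a shortest path in the spanner. This gives a piece $F'$ with the stated bounds, though not a forest.

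\emph{Shortcutting.} Break an Euler tour of $F\cup Q$ at the edges of $Q$ and at the first visit to each portal. This divides $F$ into $O(|Z|)$ walks between portals. Replacing them by shortest paths gives a piece that fits $Q$. We therefore replace the Steiner table by the $|Z|^{O(|Z|)}$ unions of $O(|Z|)$ shortest paths between portals. In Section~\ref{sec:cluster}, the walks obtained from $F'$ take the place of the $2m$ paths, and $\Lambda$ becomes a larger constant multiple of $m$. This was the only use of the fact that $F'$ is a forest.

All other steps apply as written.
\end{proof}

\appendix

\section{Constructing the Mortar Graph: A Proof of Lemma~\ref{lem:fat}}\label{app:mortar}

\begin{lemma}\label{lem:cells}
There is a constant $C_1\ge1$ such that every disc of perimeter $\ell$ can be subdivided in polynomial time into $C_1$-fat discs of total perimeter at most $4\ell$.
\end{lemma}
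\begin{proof}
\emph{Strips.} Discs of perimeter at most $3$ are fat. In any other disc, take a shortest boundary arc $S$ whose length is more than twice the distance between its ends $a,b$. Let $N$ be a shortest path from $a$ to $b$. By minimality, $N$ meets $S$ only at $a$ and $b$. Cut off the strip bounded by $S\cup N$, and continue with the remaining discs. Their total perimeter has dropped by at least $|S|/2$. It thus suffices to divide the strip into fat discs of total perimeter at most $2|S|$.

Let $d$ be the distance in the strip, and $d_S$ the distance along $S$. We have $d_S\le2d$ for all pairs on $S$ except $\{a,b\}$. Put $h(x)=d(x,N)$. Call $x\in S$ \emph{low} if $h(x)\le h(y)+d_S(x,y)/16$ for all $y\in S$. The ends $a,b$ are low. For each $y\in S$, a vertex $x$ minimizing $h(x)+d_S(x,y)/16$ is low and satisfies
\begin{equation}\label{eq:low}
h(x)+d_S(x,y)/16\le h(y).
\end{equation}

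\emph{Columns.} Put $x_0=a$. Let $x_{i+1}$ be the first low vertex after $x_i$ with $d_S(x_i,x_{i+1})\ge4(h(x_i)+h(x_{i+1}))$. The vertex $b$ always qualifies, so the sequence ends there. Join each $x_i$ to $N$ by a shortest path, its column. The columns have total length at most $|S|/8$.

Consider two vertices at distance $p$. In each of the following cases we join them by a path of length $O(p)$ along $S$, $N$ and the columns.
\begin{enumerate}[(1)]
\item Both are on $S$, on $N$, or on one column. This is immediate; the pair $\{a,b\}$ uses $N$.
\item One is on a column and the other is on $N$. The first is within $p$ of the foot of its column, and $N$ is a shortest path.
\item One is on the column of $x_i$, at distance $t>0$ from $x_i$, and the other is $y\in S$. Then
\[
h(x_i)\le h(y)+d_S(x_i,y)/16\le(p+h(x_i)-t)+(t+p)/8.
\]
So $t\le9p/7$ and $d_S(x_i,y)=O(p)$. In particular, a column meets $S$ only at its top.
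\item They are on the columns of $x_i\ne x_j$, where $\{x_i,x_j\}\ne\{a,b\}$. Then $4(h(x_i)+h(x_j))\le d_S(x_i,x_j)\le2(h(x_i)+h(x_j)+p)$. So $d_S(x_i,x_j)\le4p$, and the route through $S$ has length $O(p)$. In particular, the columns are disjoint.
\item One is $y\in S$, between $x_i$ and $x_{i+1}$, and the other is on $N$. As $h(y)\le p$, it suffices to find $j\in\{i,i+1\}$ with $h(x_j)+d_S(x_j,y)=O(h(y))$. Take $x$ from \eqref{eq:low}. If $x$ is not strictly between $x_i$ and $x_{i+1}$, one of these, $x_j$, lies between $x$ and $y$. It is low, so it also satisfies \eqref{eq:low}. Otherwise $x$ was passed over, so
\[
d_S(x_i,x)<4(h(x_i)+h(x))\le8h(x)+d_S(x_i,x)/4.
\]
Then $d_S(x_i,x)$ and $h(x_i)$ are $O(h(y))$, and $j=i$ works.
\end{enumerate}
The columns thus divide the strip into discs. For two vertices on the boundary of one such disc, the routes above stay on that boundary. The total perimeter is at most $|S|+|N|+|S|/4\le2|S|$.
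\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fat}]
Cut $G$ open along $T$ and apply Lemma~\ref{lem:cells}. Let $M$ consist of all boundary edges. Put $C=14C_1+1$, and repeat the following steps until neither adds an edge.
\begin{enumerate}
\item Attach trees to $M$ by Lemma~\ref{lem:poor} with $s=\lambda$, and cut the discs open along them.
\item If a disc is not $C$-fat, take a path $N$ between boundary vertices such that the shorter arc $S$ between them has $|S|>C|N|$. By passing to a subpath, assume that $N$ meets the boundary only at its ends. Add $N$ to $M$, and apply Lemma~\ref{lem:cells} to the disc bounded by $S\cup N$. The other side \emph{continues} the old disc.
\end{enumerate}
The process ends after polynomially many steps, with fat faces and $\lambda$-poor terminals. It remains to bound $|M|$.

Follow one disc created by Lemma~\ref{lem:cells}, of initial perimeter $\ell$, through its continuations. Let $e$ be the boundary length added by trees so far. Let $c$ be the total length of its paths $N$, and $o$ the length of original boundary cut off. Then
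\[
Cc\le\sum|S|\le o+e+c,\qquad\text{so}\qquad c\le(o+e)/(14C_1).
\]
We claim that $o\le15C_1e\le\ell/8$ as long as $e\le\ell/(120C_1)$. Suppose this holds before a cut. The cut removes at most half of the current perimeter, which is at most $\ell+e$. So afterwards $o\le7\ell/8$. Each maximal removed arc $\alpha$ of the original boundary is now bypassed by a walk of new boundary edges. The original disc was $C_1$-fat, so this walk has length at least $\min(|\alpha|,\ell-|\alpha|)/C_1\ge|\alpha|/(7C_1)$. Therefore
\[
o\le7C_1(e+c)\le7C_1e+(o+e)/2,
\]
which proves the claim.

Once $e>\ell/(120C_1)$, the bound $o=O(e)$ is trivial. In all cases the discs cut off have total perimeter $O(e)$, and so do their subdivisions. Each tree edge contributes $2$ to the value $e$ of one disc. Hence $|M|$ is at most a constant times $|T|$ plus the length of the attached trees. Lemma~\ref{lem:poor} bounds that length by $2\lambda(\pi(M)-\pi(T))$.
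\end{proof}

\section{Omitted Proof from Section~\ref{sec:mortar}}\label{app:noose}

\begin{proof}[Proof of Lemma~\ref{lem:noose}]
Let $\sigma^2=\sum_fc(f)^2$. Give each radial edge at $f$ length $c(f)/2$, so that the length of a noose is its cost. The faces of the radial graph are quadrilaterals, one for each edge, and they carry the weights. We maintain a noose of length at most $12\sigma$ whose outside has weight at most $3w/4+\mu$.

To start, remove one quadrilateral. The others form at most four classes that are connected across radial edges. Let the heaviest class be the inside. Its complement is connected, so its boundary is a simple cycle, of length at most $2\sigma$. The inside has weight at least $(w-\mu)/4$.

While the inside has weight more than $3w/4+\mu$, shrink it by one of two moves.
\begin{itemize}
\item If the noose has length at most $10\sigma$, remove an inside quadrilateral that has an edge on it. Keep the heaviest of the at most three remaining classes. Its weight exceeds $w/4$, and the length grows by at most $2\sigma$.
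\item If a path inside joins two nodes of the noose and is shorter than both arcs between them, choose one that meets the noose only at its ends. It gives two shorter nooses. Keep the one with the heavier inside.
\end{itemize}

It remains to show that a move is always available. Suppose not. Then the noose is longer than $10\sigma$, and distances between its nodes inside equal distances along it. Divide it at four nodes into arcs $N,E,S,W$, in this order, each longer than $2\sigma$. Opposite arcs are more than $2\sigma$ apart in the inside.

For $0<t<2\sigma$, let $\mathcal F_t$ consist of the face nodes $f$ on or inside the noose with $|d(f,N)-t|\le c(f)/2$. Among the nodes farther than $t$ from $N$, take the component containing $S$. The edges leaving it form a minimal cut. By planar duality they form a sequence from an edge of $E$ to an edge of $W$, in which consecutive edges lie on a common inside quadrilateral. The face end of each of these edges is in $\mathcal F_t$.

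Two distinct face nodes $f,f'$ of a quadrilateral are joined along it by a path of length $(c(f)+c(f'))/2$. After removing repetitions, we get a walk from $E$ to $W$ of length at most $\sum_{f\in\mathcal F_t}c(f)$. This sum therefore exceeds $2\sigma$. Each $f$ belongs to $\mathcal F_t$ for a range of $t$ of length at most $c(f)$. Integrating over $t$ gives $4\sigma^2\le\sum_fc(f)^2=\sigma^2$, a contradiction.
\end{proof}

\end{document}
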